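\documentclass[a4paper,12pt]{article}
\usepackage{amsfonts,amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\QED}{\hspace*{\fill}$\Box$}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\M}{\mathcal{M}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\norm}[1]{\lVert#1\rVert}

\begin{document}

\begin{center}
\Large{\bf Ergodicity of the geodesic flow on negatively curved surfaces with curvature in $L^2$}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{0.4cm}

{\bf Abstract.} We prove that the geodesic flow of a closed surface with curvature $K\leq -1$ is ergodic for the Liouville measure as soon as $K$ is square integrable. The curvature may be unbounded on every open set, and the flow is then constructed only almost everywhere. The proof makes no use of stable or unstable manifolds. It rests on an estimate for the transport equation which gives bounded invariant functions half a derivative in the velocity variable, just enough to exclude non constant characteristic functions. As a consequence, the mean ergodic theorem holds uniformly over all smooth surfaces with $K\leq -1$, a given $L^2$ bound on $K$ and a given lower bound on the systole.

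\section{Introduction}

We consider a closed connected surface $M$ with a metric written in isothermal form,
\begin{equation}\label{metric}
g=e^{2\phi}g_0,\qquad K=e^{-2\phi}(K_0-\Delta_0\phi),
\end{equation}
where $g_0$ is a smooth metric with curvature $K_0$, and $K$ is the curvature of $g$. Let $SM$ be the unit tangent bundle, $m$ the Liouville measure and $X$ the geodesic vector field.

For smooth metrics with $K<0$, E. Hopf \cite{Hopf} proved that the flow of $X$ is ergodic, and Anosov \cite{Anosov} extended this to all dimensions (see also \cite{Brin}). The hypothesis involves two derivatives of the metric, but the proofs require more. One may therefore ask whether the sign of the curvature suffices, with no control of its oscillation. We answer this for closed surfaces, assuming only that $K\in L^2$, that is $\phi\in H^2(M)$.

\begin{theorem}\label{th1}
Let $g$ be given by \eqref{metric} with $\phi\in H^2(M)$, and assume that $K\leq -1$ almost everywhere. Then every $f\in L^\infty(SM)$ such that
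\begin{equation}\label{weak}
\int_{SM}f\,X\zeta\,dm=0\quad\textrm{for all }\zeta\in C^\infty(SM)
\end{equation}
is constant. In other words, the geodesic flow of $g$ is ergodic with respect to $m$.
\end{theorem}

\begin{remark}
The meaning of $X$ and of its flow is recalled in section \ref{sec:X}. Metrics as in Theorem \ref{th1} are easy to produce. Take $g_0$ hyperbolic and any $k\in L^2(M)$ with average $1$ and a positive lower bound. Solve $\Delta_0\phi=k-1$ and subtract a large constant from $\phi$. Then $K=-ke^{-2\phi}\leq -1$. In particular, $K$ may be unbounded on every open set. Negatively curved $C^2$ or $C^{1,1}$ metrics are special cases, by the existence of isothermal coordinates.
\end{remark}

\begin{remark}
The classical proof relies on the absolute continuity of the horocycle foliations, which is derived from a modulus of continuity of the curvature. For Anosov systems which are only $C^1$, absolute continuity may fail \cite{RY}. The later criteria which we know of in the literature also restrict the oscillation of the curvature. The criterion of Burns, Masur and Wilkinson \cite{BMW} bounds its derivatives. The theorem of F. Rodriguez Hertz, J. Rodriguez Hertz and Wu \cite{RRW} in nonpositive curvature assumes a $C^{3+\textrm{Lip}}$ metric. The theorem of \cite{finite} for surfaces of finite area assumes a local H\"older estimate for $\log(1+|K|)$. Dilsavor and Thompson \cite{DT} point out that, without a bound on the derivative of the curvature, ergodicity is open even in pinched negative curvature.
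\end{remark}

\begin{remark}
We do not prove mixing, and we do not treat higher dimensions or noncompact surfaces. The exponent $2$ is critical for our argument. We do not know whether it is optimal for the statement.
\end{remark}

When $K$ is only in $L^2$, the coefficients of $X$ need not be bounded, and neither need the expansion rates. We therefore work directly with the equation $Xf=0$ and show that its bounded solutions have some regularity along the fibers of $SM$. The ingredients are the following:
\begin{itemize}
\item a positive commutator, built from a bounded function of the derivative normal to the geodesics, whose sign does not depend on the size of the curvature,

\item a velocity averaging estimate for products of frequency localized pieces of $f$, which controls the error term of this commutator by $\norm{K}_{L^2}$ and by the positive term itself,

\item the fact that a characteristic function whose increments satisfy $\norm{f(\cdot+h)-f}^2_{L^2}=o(h)$ is constant.
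\end{itemize}
Each of these has antecedents. The positivity is that of the Guillemin--Kazhdan identity \cite{GK}, and our multiplier is an escape function in the sense of Faure and Sj\"ostrand \cite{FS}. Velocity averaging goes back to \cite{GLPS}. We prove our version by the commutator method of Jabin, Lin and Tadmor \cite{JLT} and Ars\'enio and Lerner \cite{AL}; see also \cite{PU} for the Hilbert transform on the fibers. For the third ingredient, see \cite{Brezis}. The same threshold $o(h)$ appears in the local ergodic theorem of Sinai and Chernov \cite{SC}.

\vspace{0.2cm}

The paper is organized as follows. Section \ref{sec:main} states the main estimate, which concerns smooth metrics, and a uniform ergodic theorem. The main estimate is proved in section \ref{sec:th2}. We deduce Theorem \ref{th1} in section \ref{sec:th1}, and the uniform ergodic theorem in section \ref{sec:th3}.

\section{Main results}\label{sec:main}

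Ergodicity passes from a finite cover to the base, so we assume from now on that $M$ is oriented.

\subsection{The geodesic vector field}\label{sec:X}

For $v\in SM$, let $v_\theta$ be its rotation by the angle $\theta$. Let $V$ be the generator of these rotations and $H=[V,X]$. We set $\ka=-K$. For a smooth metric, $X$, $H$ and $V$ preserve $m$ and satisfy the structure equations (see for instance \cite{PSU})
\begin{equation}\label{struct}
[V,X]=H,\qquad [V,H]=-X,\qquad [X,H]=-\ka V.
\end{equation}
The flow $h_y$ of $H$ transports $v$ in parallel along the geodesic with initial velocity $v_{\pi/2}$.

For the metric \eqref{metric}, we identify $SM$ with the unit tangent bundle of $g_0$ by normalizing vectors. Then
\begin{equation}\label{conf}
X=e^{-\phi}\big(X_0+(H_0\phi)V\big),\qquad m=e^{2\phi}m_0,
\end{equation}
where the index $0$ refers to $g_0$. If $\phi\in H^2(M)$, then $\phi$ is continuous, and we take \eqref{conf} as a definition. The vector field $e^{2\phi}X$ has $H^1$ coefficients and is divergence free for $m_0$. By \cite{DL}, it has an almost everywhere defined flow, whose bounded invariant functions are the solutions of \eqref{weak}. The geodesic flow is its time change by the factor $e^{-2\phi}$, and has the same invariant functions. Only the formulation \eqref{weak} is used below.

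\subsection{Assumptions for the main estimate}

The main estimate concerns a smooth metric $g$. Let $A\geq 1$, $L\geq 1$ and $0<\ep\leq 1$.

\vspace{0.2cm}

{\em\noindent{\bf Assumption 1} (curvature): $\ka\geq 1/2$ and $\norm{\ka}_{L^2(M)}\leq A$.

\vspace{0.1cm}

\noindent{\bf Assumption 2} (volume growth): in the universal cover $\widetilde M$, every ball of radius $s>0$ has area at most $As^2e^{As}$.

\vspace{0.1cm}

\noindent{\bf Assumption 3} (splitting of the curvature): $\ka=\ka_1+\ka_2$, where $\norm{\ka_1}_{L^2(M)}\leq\ep$ and $\norm{\nabla\ka_2}_{L^\infty(M)}\leq L$.}

\vspace{0.2cm}

\noindent Note that Assumption 1 bounds the area of $M$ by $4A^2$.

\subsection{Statements}

Fix $w\in C^\infty_c(-1,1)$ with $0\leq w\leq 1$ and $w=1$ on $[-1/2,1/2]$. To a function $f$ on $SM$ we associate
\begin{equation}\label{lift}
F(v,p)=w(p)f(v_{\arctan p}),\qquad (v,p)\in SM\times\R.
\end{equation}
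We denote by $\widehat F(v,\eta)$ its unitary Fourier transform in $p$.

\begin{theorem}\label{th2}
Let $g$ be a smooth metric satisfying Assumptions 1--3. Let $f\in C^\infty(SM)$ with $|f|\leq 1$ and $\delta:=\norm{Xf}_{L^2(SM)}\leq 1$. Then, for all $\mu\geq 1$,
\begin{equation}\label{mainest}
\int_{SM}\int_\mu^{2\mu}|\widehat F(v,\eta)|^2d\eta\,dm\leq C\left(\delta+\frac{\ep}{\mu}+\frac{L^2}{\mu^2}\right),
\end{equation}
where $C$ depends only on $A$.
\end{theorem}

Theorem \ref{th1} also has a consequence for smooth metrics. Let $\varphi_t$ denote the geodesic flow.

\begin{theorem}\label{th3}
For all $A,\tau>0$ there is $T_0$ with the following property. Let $(M,g)$ be a smooth closed connected oriented surface with $K\leq -1$, $\norm{K}_{L^2(M)}\leq A$ and no closed geodesic shorter than $1/A$. Let $\psi\in C^1(SM)$ have mean zero and satisfy $|\psi|+|X\psi|+|H\psi|+|V\psi|\leq 1$. Then
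$$\left\lVert\frac{1}{T}\int_0^T\psi\circ\varphi_t\,dt\right\rVert_{L^2(SM)}\leq\tau\quad\textrm{for all }T\geq T_0.$$
\end{theorem}

\begin{remark}
The time $T_0$ depends neither on $\sup|K|$ nor on the derivatives of $K$. It is obtained by compactness and is not explicit.
\end{remark}

\section{Proof of Theorem \ref{th2}}\label{sec:th2}

In this section, implicit constants depend only on $A$ and on the fixed cutoff functions. We regard a function $u(v,p)$ as a function on $SM$ with values in $L^2(\R)$. Thus $|u|$ and $(u,u')$ denote the norm and scalar product in $L^2(dp)$, which are functions of $v$. We also set
$$(u,u')_*=((1+p^2)u,u'),\qquad |u|_*^2=(u,u)_*,\qquad |u|_-=|(1+p^2)^{-1}u|.$$
The symbols $\norm{\cdot}$ and $\langle\cdot,\cdot\rangle$ refer to $L^2(SM\times\R)$, or to $L^2(SM)$ for scalar functions. Integrals with no indicated measure are over $SM$, with respect to $m$.

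\subsection{The basic computation}

By \eqref{struct}, we have $(\cos\theta\,X+\sin\theta\,H)[f(v_\theta)]=(Xf)(v_\theta)$. Hence $F$ solves
\begin{equation}\label{eqF}
YF=E,\qquad Y:=X+pH,\qquad E:=w(p)\sqrt{1+p^2}\,(Xf)(v_{\arctan p}).
\end{equation}
If $x$ is the base point of $v$, then
\begin{equation}\label{gamma}
|E|(v)\lesssim\gamma(x):=\norm{Xf}_{L^2(S_xM)},\qquad\norm{\gamma}_{L^2(M)}=\delta.
\end{equation}
Since $V[f(v_\theta)]=\partial_\theta[f(v_\theta)]$, we also have
\begin{equation}\label{VF}
VF=\partial_p\big((1+p^2)F\big)+F_1,
\end{equation}
where $F_1$ is bounded by a universal constant and supported in $|p|\leq 1$.

The benefit of the additional variable $p$ is that the self-adjoint operators
$$D=-iH,\qquad P=-i\partial_p$$
commute. Let $\sigma$ be their joint spectral measure for the vector $F$. It is a positive measure in the variables $(\xi,\eta)$, with total mass $\norm{F}^2\lesssim 1$. We define
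\begin{equation}\label{defM}
\Psi(\mu)=\int_{\mu\leq\eta\leq 2\mu}\left(1+\frac{|\xi|}{\mu}\right)d\sigma,\qquad\M(\mu)=\sup_{\mu'\geq\mu}\Psi(\mu').
\end{equation}
The left-hand side of \eqref{mainest} is at most $\M(\mu)$. Since $F$ is smooth, $\int(1+|\xi|)d\sigma<\infty$, so that $\M(\mu)$ is finite.

The following formal computation explains the strategy and is not used in the proof. We have $[Y,P]=-D$ and $[Y,D]=i\ka V$, and by \eqref{VF}, $-iV$ acts like $(1+p^2)P$. Let $\chi$ be nondecreasing and supported in $\eta>0$. Then $-[Y,\arctan(D/N)\chi(P/\mu)]$ should have the symbol
$$\ka(1+p^2)\frac{N\eta}{N^2+\xi^2}\,\chi(\eta/\mu)+\frac{\xi}{\mu}\arctan(\xi/N)\,\chi'(\eta/\mu).$$
Both terms are nonnegative, however large $\ka$ is. The difficulty is that $\ka$ does not commute with functions of $D$, and that no derivative of $\ka$ is available to bound the resulting error. We will write this error as $\int\ka\,H\rho$, where $\rho$ is an integral in $p$ of a product of two pieces of $F$, and estimate $H\rho$ in $L^2$.

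\subsection{Structure of the proof of Theorem \ref{th2}}

There are three preparatory steps. We commute $X$ and $V$ with the resolvents of $H$, we estimate velocity averages of products, and we derive an identity at each frequency. These identities are then summed.

\subsubsection{Step 1: commutation with the resolvents of $H$}

Let $\mu\geq 1$ and $N\geq N_*:=8A$. We introduce
$$R_\pm u=N(N\pm H)^{-1}u=N\int_0^\infty e^{-Ny}\,u\circ h_{\mp y}\,dy.$$
These operators are averages against a probability density. They are therefore contractions on every $L^q(SM)$, and they satisfy $|R_\pm u|\leq R_\pm|u|$ and $(R_\pm|u|)^2\leq R_\pm|u|^2$. Moreover,
\begin{equation}\label{res}
R_\pm^*=R_\mp,\qquad HR_\pm=\pm N(1-R_\pm),\qquad 2R_+R_-=R_++R_-.
\end{equation}

For $\beta\in C_c^\infty(\R)$, we write $F_\beta=\beta(P/\mu)F$. We write $\eta\beta$ for the function $\eta\mapsto\eta\beta(\eta)$. From \eqref{eqF} and $[p,\beta(P/\mu)]=i\mu^{-1}\beta'(P/\mu)$, we get
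\begin{equation}\label{eqFb}
YF_\beta=\beta(P/\mu)E-\mu^{-1}DF_{\beta'}.
\end{equation}
Recall that $F$ is bounded by $1$ and supported in $|p|\leq 1$. Hence, for any nonempty product $T$ of the operators $R_\pm$, the functions
\begin{equation}\label{point}
F_\beta,\quad TF_\beta,\quad N^{-1}HTF_\beta\quad\textrm{are pointwise }O\big((1+p^2)^{-2}\big),
\end{equation}
uniformly in $\mu$ and $N$.

\begin{proposition}\label{prop1}
Let $T$ be a product of one or two of the operators $R_\pm$. Then $TF_\beta$ belongs to $W^{1,1}\cap L^\infty(SM;L^2(\R))$, and
\begin{equation}\label{VT}
\big|VTF_\beta-i\mu(1+p^2)TF_{\eta\beta}\big|\lesssim 1+r,
\end{equation}
where $r\geq 0$ is a function on $SM$ such that
\begin{equation}\label{r}
\int\ka\,r\lesssim\mu N^{-2}+N^{-1}.
\end{equation}
Furthermore, for $u=F_\beta$ or $u=R_+F_\beta$,
\begin{equation}\label{XR}
XR_\pm u=R_\pm Xu\pm N^{-1}R_\pm(\ka VR_\pm u),
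\end{equation}
and the same holds with $Y$ in place of $X$.
\end{proposition}
The proof is given in section \ref{sec:prop1}.

\subsubsection{Step 2: velocity averages of products}

Let $\vartheta$ be smooth, equal to $0$ for $\eta\leq 1/2$ and to $1$ for $\eta\geq 4$, with $\vartheta'>0$ in between. We set
$$\chi=\sin^2(\pi\vartheta/2),\qquad b(\eta)=\big(\chi(\eta)-\chi(\eta/2)\big)^{1/2},\qquad\tilde b(\eta)=\sqrt\eta\,b(\eta).$$
The function $b$ is positive on $(1/2,8)$ and vanishes elsewhere. It is smooth, since it equals $\sin(\pi\vartheta(\eta)/2)$ for $\eta\leq 1$ and $\cos(\pi\vartheta(\eta/2)/2)$ for $\eta\geq 4$. We define
\begin{equation}\label{defZ}
a=R_+F_{\tilde b},\qquad Z(N,\mu)=\frac{\mu}{N}\int\ka\,|a|_*^2,
\end{equation}
and the two velocity averages
\begin{equation}\label{defrho}
\rho_0=|a|_*^2,\qquad\rho_1=(R_+a,R_-a)_*.
\end{equation}
The trivial bound for $H\rho_0$ and $H\rho_1$ is $O(N)$. The next proposition gains half a derivative over it.

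\begin{proposition}\label{prop2}
For $\mu\geq 1$ and $N\geq N_*$, we have
\begin{equation}\label{avg}
\norm{H\rho_0}^2+\norm{H\rho_1}^2\lesssim N\big(Z(N,\mu)+\delta\big)+\frac{N^2}{\mu}\M(\mu/2)+1+\frac{\mu^2}{N^2}.
\end{equation}
\end{proposition}
The proof is given in section \ref{sec:prop2}.

\subsubsection{Step 3: the identity at one frequency}

We define $\E(N,\mu)$ by the identity
\begin{equation}\label{defE}
\begin{split}
Z(N,\mu)+\int\xi\arctan(\xi/N)&\,\partial_\eta\big[b(\eta/\mu)^2\big]\,d\sigma\\
&=2\re\big\langle b(P/\mu)E,\arctan(D/N)F_b\big\rangle+\E(N,\mu).
\end{split}
\end{equation}

\begin{proposition}\label{prop3}
Let $N_*\leq N\leq\mu$ and $\Omega=\mu^2N^{-3}(\ep+L^2/N)$. Then
\begin{align}
|\E(N,\mu)|&\lesssim\mu/N,\label{E1}\\
|\E(N,\mu)|&\lesssim\Omega^{1/2}\big(\M(\mu/2)+\delta\big)^{1/2}+\Omega.\label{E2}
\end{align}
\end{proposition}
The proof is given in section \ref{sec:prop3}.

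\subsubsection{Proof of Theorem \ref{th2}}

Let $0<c<1$ be a constant to be fixed below, and let $\mu\geq\mu_*:=N_*/c$. For $j\geq 0$, we set
$$\mu_j=2^j\mu,\qquad N_j=c\,2^{3j/4}\mu,\qquad\omega(\mu)=\frac{\ep}{\mu}+\frac{L^2}{\mu^2}.$$
Then $N_*\leq N_j\leq\mu_j$. We sum \eqref{defE} over the pairs $(N_j,\mu_j)$ and examine each term. Until $c$ is fixed, implicit constants are independent of $c$.

\vspace{0.2cm}

\noindent{\bf The terms involving $\sigma$.} Let $\chi_j(\eta)=\chi(\eta/\mu_j)$, so that $b(\eta/\mu_j)^2=\chi_j-\chi_{j+1}$. Summing by parts in $j$, we find that these terms add up to
$$\int\xi\arctan(\xi/N_0)\,\chi_0'\,d\sigma-\sum_{j\geq 1}\int\xi\big(\arctan(\xi/N_{j-1})-\arctan(\xi/N_j)\big)\chi_j'\,d\sigma.$$
There is no boundary term at infinity, since $\int|\xi|d\sigma<\infty$. We have
$$0\leq\xi\big(\arctan(\xi/N_{j-1})-\arctan(\xi/N_j)\big)=\int_{N_{j-1}}^{N_j}\frac{\xi^2}{N^2+\xi^2}\,dN\leq N_j.$$
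For $j\geq 1$, the function $\chi_j'$ is $O(\mu_j^{-1})$ and is supported in $[\mu_j/2,4\mu_j]\subset[\mu,\infty)$. The sum over $j\geq 1$ is thus bounded by a constant times
$$\sum_{j\geq 1}\frac{N_j}{\mu_j}\M(\mu)\lesssim c\,\M(\mu).$$

\noindent{\bf The terms involving $E$.} Since $\sum_jb(\eta/\mu_j)^2\leq 1$, the Cauchy--Schwarz inequality bounds their sum by $\pi\norm{E}\norm{F}\lesssim\delta$.

\vspace{0.2cm}

\noindent{\bf The error terms with $j\geq 1$.} For the pair $(N_j,\mu_j)$, we have $\Omega\leq c^{-4}2^{-j/4}\omega(\mu)$, and $\M(\mu_j/2)\leq\M(\mu)$. By \eqref{E2} and Young's inequality,
$$\sum_{j\geq 1}|\E(N_j,\mu_j)|\lesssim c\big(\M(\mu)+\delta\big)+c^{-5}\omega(\mu).$$

\noindent{\bf The positive terms.} We discard $Z(N_j,\mu_j)\geq 0$ for $j\geq 1$. On $[1,2]$, both $\tilde b$ and $\chi'$ are bounded from below. Using $\ka\geq 1/2$ and writing $z=|\xi|/\mu$, we obtain
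$$Z(N_0,\mu)+\int\xi\arctan(\xi/N_0)\chi_0'\,d\sigma\gtrsim\int_{\mu\leq\eta\leq 2\mu}\left(\frac{c}{c^2+z^2}+z\arctan\frac{z}{c}\right)d\sigma.$$
If $z\leq c^{1/3}$, the first term of the integrand is at least $c^{1/3}/2$. If $z\geq c^{1/3}$, the second is at least $\pi z/4$. In both cases the integrand is $\gtrsim c^{1/3}(1+z)$.

\vspace{0.2cm}

\noindent{\bf End of the proof.} We have shown that
$$c^{1/3}\Psi(\mu)\lesssim c\,\M(\mu)+\delta+c^{-5}\omega(\mu)+|\E(c\mu,\mu)|.$$
We now fix $c$, depending only on $A$, so small that this implies
$$\Psi(\mu)\leq\tfrac12\M(\mu)+C\big(\delta+\omega(\mu)+|\E(c\mu,\mu)|\big).$$
The functions $\M$ and $\omega$ are finite and nonincreasing. Taking the supremum over frequencies $\mu'\geq\mu$ gives
\begin{equation}\label{Mineq}
\M(\mu)\lesssim\delta+\omega(\mu)+\sup_{\mu'\geq\mu}|\E(c\mu',\mu')|,\qquad\mu\geq\mu_*.
\end{equation}
Inserting \eqref{E1} in \eqref{Mineq} yields $\M(\mu_*)\lesssim L^2$. Inserting \eqref{E2} instead, and using Young's inequality, yields
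\begin{equation}\label{iter}
\M(\mu)\leq\tfrac18\M(\mu/2)+C\big(\delta+\omega(\mu)\big),\qquad\mu\geq\mu_*.
\end{equation}
We iterate \eqref{iter} until the frequency lies in $[\mu_*,2\mu_*)$. Since $\omega(\mu/2)\leq 4\omega(\mu)$, we get
$$\M(\mu)\lesssim L^2\mu^{-3}+\delta+\omega(\mu)\lesssim\delta+\omega(\mu).$$
This proves \eqref{mainest} for $\mu\geq\mu_*$. For $1\leq\mu\leq\mu_*$, it follows from $\norm{F}\lesssim 1$ and $L\geq 1$. \QED

\subsection{Proof of Proposition \ref{prop1} (commutation with the resolvents)}\label{sec:prop1}

\subsubsection{An average bound for Jacobi fields}

Let $J(y,v)$ be the solution of $J''=\ka(h_yv)J$ with $J(0)=0$ and $J'(0)=1$. For smooth $u$, we have
\begin{equation}\label{jac}
V(u\circ h_y)=J'\,(Vu)\circ h_y-J\,(Xu)\circ h_y,
\end{equation}
as one checks by differentiating in $y$ and using \eqref{struct}. Since $\ka>0$, we have $J'\geq 1$ and $|J|\leq|y|J'$.

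In polar coordinates centered at a lift $\tilde x\in\widetilde M$ of $x$, the area element is $|J|\,dy\,d\theta$. Since $J'-1=\int_0^y\ka J$, it follows that
$$\int_{S_xM}\big(J'(y,v)-1\big)\,d\theta=\int_{B(\tilde x,|y|)}\ka.$$
Consider the operator on $L^2(M)$ which integrates the lift of a function over the ball $B(\tilde x,|y|)$. It is symmetric, so by Schur's test and Assumption 2 its norm is at most $Ay^2e^{A|y|}$. Therefore
\begin{equation}\label{GB}
\int\ka\,\big(J'(y,\cdot)-1\big)\leq A^3y^2e^{A|y|}.
\end{equation}
Since $N\geq 8A$, we conclude that
\begin{equation}\label{r1}
r_1:=\int_\R Ne^{-N|y|/4}\big(J'(y,\cdot)-1\big)dy\quad\textrm{satisfies}\quad\int\ka\,r_1\lesssim N^{-2}.
\end{equation}

\subsubsection{Regularity of $TF_\beta$ and proof of \eqref{XR}}

We have $Tu=\int_\R t(y)\,u\circ h_y\,dy$, where $t$ is smooth away from $0$ and satisfies there
\begin{equation}\label{kernel}
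|t|+N^{-1}|t'|\lesssim Ne^{-N|y|/2}.
\end{equation}
The differential $dh_y$ is expressed in terms of solutions of the Jacobi equation with unit initial data. These solutions and their derivatives are bounded by $C_g(|J|+J')$, where $C_g$ may depend on the smooth metric $g$. For $|y|\leq 1$ this follows from compactness. For $|y|\geq 1$ it follows by comparison with a multiple of $J$, since $\ka>0$. By \eqref{GB} and \eqref{kernel}, $T$ thus maps $C^1$ into $W^{1,1}\cap L^\infty$. The constant $C_g$ is used only for this qualitative statement.

Next, let $u$ be as in \eqref{XR} and $u'=R_\pm u$. We apply $X$ to $(N\pm H)u'=Nu$ and use \eqref{struct}. In the sense of distributions,
$$(N\pm H)Xu'=NXu\pm\ka Vu'.$$
Both $Xu'$ and the right-hand side belong to $L^1$, where $N\pm H$ is invertible. This proves \eqref{XR}. The version with $Y$ follows because $pH$ commutes with $R_\pm$.

\subsubsection{Proof of \eqref{VT} and \eqref{r}}

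For $\beta_1\in C_c^\infty(\R)$, the commutator $[p^2,\beta_1(P/\mu)]$ is a linear combination of $\mu^{-1}\beta_1'(P/\mu)p$ and $\mu^{-2}\beta_1''(P/\mu)$. Together with \eqref{VF}, this gives
\begin{equation}\label{VFb}
\big|VF_\beta-i\mu(1+p^2)F_{\eta\beta}\big|\lesssim 1,\qquad|VF_\beta|\lesssim\mu.
\end{equation}
It therefore suffices to bound $VTF_\beta-TVF_\beta$. By \eqref{eqFb},
$$XF_\beta=HB+\beta(P/\mu)E,\qquad B:=i\mu^{-1}F_{\beta'}-pF_\beta,\qquad|B|\lesssim 1.$$
We insert this in \eqref{jac} and integrate the term $HB$ by parts in $y$. There is no contribution from $y=0$ since $J(0)=0$, and none from infinity at points where $r_1$ is finite. We obtain
$$VTF_\beta-TVF_\beta=\int_\R\Big(t\,(J'-1)\,(VF_\beta)\circ h_y+(tJ)'\,B\circ h_y-tJ\,\big(\beta(P/\mu)E\big)\circ h_y\Big)dy.$$
By \eqref{VFb}, the first term contributes $O(\mu r_1)$. By \eqref{kernel} and $|J|\leq|y|J'$, we have $|(tJ)'|\lesssim Ne^{-N|y|/4}J'$, so the second term contributes $O(1+r_1)$. By \eqref{gamma}, the third term contributes $O(r_2)$, where
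$$r_2=\int_\R Ne^{-N|y|/2}\,|J|\,\gamma\circ h_y\,dy.$$
Using polar coordinates, Schur's test and Assumption 2 once more, we find
$$\int\ka\,r_2=2\int_M\ka(x)\int_{\widetilde M}Ne^{-Nd(\tilde x,x')/2}\gamma(x')\,dx'dx\lesssim N^{-1}\norm{\ka}_{L^2}\norm{\gamma}_{L^2}\lesssim N^{-1}.$$
In view of \eqref{r1}, the estimates \eqref{VT} and \eqref{r} hold with $r=\mu r_1+r_2$. \QED

\subsection{Proof of Proposition \ref{prop2} (velocity averages of products)}\label{sec:prop2}

We abbreviate $\M=\M(\mu/2)$, $Z=Z(N,\mu)$ and $\Gamma=\norm{H\rho_0}+\norm{H\rho_1}$. By \eqref{point}, $\Gamma$ is finite. Let $(a_1,a_2)$ be one of the pairs $(a,a)$ and $(R_+a,R_-a)$, and set
$$G=(1+p^2)\,a_1\overline{a_2},\qquad\rho=\int_\R G\,dp.$$
Thus $\rho$ is $\rho_0$ or $\rho_1$.

\subsubsection{A commutator identity}

By Proposition \ref{prop1}, \eqref{res} and \eqref{point}, both $G$ and $HG$ belong to $W^{1,1}\cap L^\infty(SM;L^2(\R))$. In particular, $HXG=XHG+\ka VG$ is integrable. This justifies the integrations by parts below.

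Let $S=\operatorname{sgn}(P)$. Taking the Fourier transform in $p$, we have
$$2\re\,(pHG,SDG)=-\int_\R\operatorname{sgn}(\eta)\,\partial_\eta|\widehat{DG}|^2d\eta=\frac{1}{\pi}|H\rho|^2.$$
Since $X$ is skew-adjoint and commutes with $S$, we also have
$$2\re\langle XG,SDG\rangle=-\langle[X,D]G,SG\rangle=-i\langle\ka VG,SG\rangle.$$
We add these two identities and use that $S$ is an isometry of $L^2(\R)$. This yields
\begin{equation}\label{comm}
\norm{H\rho}^2\lesssim\int|YG|\,|HG|+\int\ka\,|VG|\,|G|.
\end{equation}

\subsubsection{Estimate of the right-hand side of \eqref{comm}}

We introduce
$$q=|a|+R_+|a|+R_-|a|,\qquad Q=\max_T\int\ka\,T|a|^2,$$
where $T$ ranges over the products of at most three operators $R_\pm$, including the identity. We have $q\lesssim 1$ and $\norm{q}\lesssim\min(1,\M^{1/2})$. Estimating one factor of $G$ by \eqref{point} and the other in $L^2(dp)$, we get
\begin{equation}\label{Gbounds}
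|G|\lesssim q,\quad|HG|\lesssim Nq,\quad|VG|\lesssim|Va_1|_-+|Va_2|_-,\quad|YG|\lesssim|Ya_1|_-+|Ya_2|_-.
\end{equation}
Since $|\eta\tilde b|\leq 8\tilde b$, Plancherel's theorem in $p$ and \eqref{VT} give
\begin{equation}\label{Va}
|Va'|_-\lesssim\mu q+1+r\qquad\textrm{for }a'\in\{a,R_+a,R_-a\}.
\end{equation}
By \eqref{r}, the second term in \eqref{comm} therefore satisfies
\begin{equation}\label{t1}
\int\ka\,|VG|\,|G|\lesssim\mu Q+1+\mu N^{-2}.
\end{equation}

We turn to the first term. Write $a_i=T_ia$ with $T_i\in\{1,R_+,R_-\}$. By \eqref{XR}, $Ya_i$ is the sum of $T_iR_+YF_{\tilde b}$ and of at most two terms of the form $\pm N^{-1}T'(\ka Va')$. Here $a'$ is as in \eqref{Va}, and $T'$ is a product of one or two resolvents.

By \eqref{eqFb} and $\norm{DR_+}\leq N$, we have $\norm{R_+YF_{\tilde b}}\lesssim\delta+N\mu^{-1}\M^{1/2}$. The corresponding contribution to $\int|YG|\,|HG|$ is thus bounded by a constant times
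\begin{equation}\label{t2}
N\big(\delta+N\mu^{-1}\M^{1/2}\big)\norm{q}\lesssim N\delta+N^2\mu^{-1}\M.
\end{equation}
For the remaining terms, we move $T'$ onto $q$ and use \eqref{Va}, Jensen's inequality and \eqref{r}. Each contributes at most a constant times
\begin{equation}\label{t3}
\begin{split}
\int\ka\,|Va'|_-\,T'^*q&\lesssim\mu\int\ka\big(q^2+(T'^*q)^2\big)+\int\ka(1+r)\\
&\lesssim\mu Q+1+\mu N^{-2}.
\end{split}
\end{equation}
Combining \eqref{comm} with \eqref{t1}, \eqref{t2} and \eqref{t3}, for both pairs $(a_1,a_2)$, we obtain
\begin{equation}\label{Gamma}
\Gamma^2\lesssim\mu Q+N\delta+N^2\mu^{-1}\M+1+\mu N^{-2}.
\end{equation}

\subsubsection{End of the proof of Proposition \ref{prop2}}

It remains to compare $Q$ with $Z$. By \eqref{res}, $1-R_\pm=\pm N^{-1}R_\pm H$. Hence $\norm{T\rho_0-\rho_0}\leq 3N^{-1}\Gamma$ for every $T$ in the definition of $Q$. Since $|a|^2\leq\rho_0$ and $\ka$ is bounded in $L^2$,
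$$\mu Q\lesssim\mu\int\ka\,\rho_0+\mu N^{-1}\Gamma=NZ+\mu N^{-1}\Gamma.$$
We insert this in \eqref{Gamma} and absorb the term $\mu N^{-1}\Gamma$ by Young's inequality. This gives \eqref{avg}. \QED

\subsection{Proof of Proposition \ref{prop3} (the identity at one frequency)}\label{sec:prop3}

We fix $\mu$, and abbreviate $\M=\M(\mu/2)$, $Z_N=Z(N,\mu)$ and $\E_N=\E(N,\mu)$.

\subsubsection{Reduction to resolvents}

For any $N\geq N_*$, let
$$I_N=2\re\Big\langle XF_b,\frac{ND}{N^2+D^2}F_b\Big\rangle.$$
We have $\int_N^\infty\xi(n^2+\xi^2)^{-1}dn=\arctan(\xi/N)$. The spectral theorem then gives
$$\int_N^\infty I_n\frac{dn}{n}=2\re\langle XF_b,\arctan(D/N)F_b\rangle.$$
On the right-hand side we may replace $X$ by $Y$, because $pH$ is skew-symmetric and commutes with functions of $D$. Using \eqref{eqFb} and comparing with \eqref{defE}, we obtain
\begin{equation}\label{Eint}
\E_N=Z_N-\int_N^\infty I_n\frac{dn}{n}.
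\end{equation}

Next, $ND(N^2+D^2)^{-1}=(R_--R_+)/(2i)$. Let $u_\pm=R_\pm F_b$. By \eqref{XR}, and since $V$ commutes with $\ka$,
$$I_N=-\frac{1}{2i}\big\langle[X,R_--R_+]F_b,F_b\big\rangle=\frac{1}{N}\re\int\ka\,(-iVu_+,u_-).$$
By \eqref{VT}, $-iVu_+=\mu(1+p^2)R_+F_{\eta b}+O(1+r)$. Choose a real $s\in C_c^\infty(\R)$ equal to $\sqrt\eta$ on the support of $b$. Then $R_+F_{\eta b}=s(P/\mu)a$ and $s(P/\mu)u_-=R_-F_{\tilde b}$, while $|[p^2,s(P/\mu)]a|\lesssim\mu^{-1}$ by \eqref{point}. Consequently,
\begin{equation}\label{IN}
I_N=\frac{\mu}{N}\int\ka\,\re\,(a,R_-F_{\tilde b})_*+O\left(\frac1N\int\ka\,(1+r)\,|u_-|\right).
\end{equation}
By \eqref{point} and \eqref{r}, we have $|I_N|\lesssim\mu/N$ and $Z_N\lesssim\mu/N$. In view of \eqref{Eint}, this proves \eqref{E1}.

\subsubsection{A pointwise identity}

We claim that
\begin{equation}\label{ptw}
\re\,(a,R_-F_{\tilde b})_*=-N^2\partial_N\big(N^{-1}|a|_*^2\big)+2N^{-1}\re H\rho_1.
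\end{equation}
Indeed, $N\partial_NR_+=R_+-R_+^2$, so that
$$-N^2\partial_N\big(N^{-1}|a|_*^2\big)=2\re\,(R_+a,a)_*-|a|_*^2.$$
By \eqref{res}, $HR_+a=N(a-R_+a)$ and $HR_-a=N(R_-a-a)$, so that
$$2N^{-1}\re H\rho_1=2\re\,(a,R_-a)_*-2\re\,(R_+a,a)_*.$$
Adding these two equalities and using $2R_-a=a+R_-F_{\tilde b}$, we obtain \eqref{ptw}.

We insert \eqref{ptw} in \eqref{IN}. Using $|u_-|\lesssim 1$, $\norm{u_-}\lesssim\M^{1/2}$ and \eqref{r}, we get
\begin{equation}\label{ode}
|I_N+N\partial_NZ_N|\lesssim\frac{\mu}{N^2}\left|\int\ka\,H\rho_1\right|+\frac{\M^{1/2}}{N}+\frac{\mu}{N^3}+\frac{1}{N^2}.
\end{equation}
We now split $\ka$ as in Assumption 3 and integrate by parts in the term containing $\ka_2$. Since $|\rho_1|\lesssim|R_+a|$ by \eqref{point}, this gives
\begin{equation}\label{split}
\left|\int\ka\,H\rho_1\right|\lesssim\ep\norm{H\rho_1}+L\,\M^{1/2}.
\end{equation}

\subsubsection{End of the proof of Proposition \ref{prop3}}

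Let $N_*\leq N\leq\mu$, and set $\overline Z=\sup_{n\geq N}Z_n$, which is finite. Since $Z_n\to 0$ as $n\to\infty$, \eqref{Eint} yields
$$\sup_{n\geq N}|\E_n|\leq\int_N^\infty|I_n+n\partial_nZ_n|\frac{dn}{n}.$$
We bound the integrand by \eqref{ode}, \eqref{split} and Proposition \ref{prop2}. Every resulting term is a negative power of $n$, so that
\begin{align*}
\sup_{n\geq N}|\E_n|\lesssim{}&\ep\left(\frac{\mu}{N^{3/2}}(\overline Z+\delta)^{1/2}+\frac{\mu^{1/2}}{N}\M^{1/2}+\frac{\mu}{N^2}+\frac{\mu^2}{N^3}\right)\\
&+\left(\frac{L\mu}{N^2}+\frac1N\right)\M^{1/2}+\frac{\mu}{N^3}+\frac{1}{N^2}.
\end{align*}
Using $N\leq\mu$ and $\ep\leq 1\leq L$, we deduce
\begin{equation}\label{last}
\sup_{n\geq N}|\E_n|\lesssim\Omega^{1/2}(\overline Z+\M+\delta)^{1/2}+\Omega.
\end{equation}
On the other hand, \eqref{defE} shows that $Z_n\lesssim\M+\delta+|\E_n|$ for every $n\geq N$. Together with \eqref{last} and Young's inequality, this gives $\overline Z\lesssim\M+\delta+\Omega$. Substituting this back in \eqref{last}, we obtain \eqref{E2}. \QED

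\section{Proof of Theorem \ref{th1}}\label{sec:th1}

\subsection{Approximation of the invariant function}

We use the commutator lemma of DiPerna and Lions \cite[Lemma II.1]{DL} in the following form. If $W$ is an $H^1_{loc}$ vector field on $\R^3$, $f\in L^\infty_{loc}$, and $\varrho_t$ are standard mollifiers, then
$$(W\cdot\nabla f)*\varrho_t-W\cdot\nabla(f*\varrho_t)\longrightarrow 0\quad\textrm{in }L^2_{loc}\textrm{ as }t\to 0.$$

Let $f$ satisfy \eqref{weak}. We may assume that $0\leq f\leq 1$. We mollify $f$ in finitely many charts of $SM$, and patch the results together with a partition of unity $(\alpha_i)$. The terms containing $X\alpha_i$ converge in $L^2$ to $f\sum_iX\alpha_i=0$. The lemma, applied to $W=e^{2\phi}X$, thus provides smooth functions $f_j$ such that
\begin{equation}\label{approx}
0\leq f_j\leq 1,\qquad f_j\to f\textrm{ in }L^2,\qquad Xf_j\to 0\textrm{ in }L^2.
\end{equation}
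By the chain rule and \eqref{approx}, $\Theta(f)$ satisfies \eqref{weak} for every $\Theta\in C^1(\R)$. By dominated convergence, so does the characteristic function of each set $\{f>t\}$. It therefore suffices to treat the case where $f$ takes only the values $0$ and $1$, which we now assume.

\subsection{Approximation of the metric}

Let $\phi_j=e^{t_j\Delta_0}\phi$ with $t_j\to 0$, and $g_j=e^{2\phi_j}g_0$. Then $\phi_j\to\phi$ in $H^2$ and uniformly, so that $\ka_j\to\ka$ in $L^2$. By \eqref{metric} and $\ka\geq 1$,
$$\ka_je^{2\phi_j}=e^{t_j\Delta_0}(\ka e^{2\phi})+e^{t_j\Delta_0}K_0-K_0\geq e^{t_j\Delta_0}(e^{2\phi})-o(1),$$
where $o(1)$ is uniform on $M$. Hence $\ka_j\geq 1/2$ for large $j$. The metrics $g_j$ are uniformly bi-Lipschitz to $g_0$. Thus they satisfy Assumptions 1 and 2 with a constant $A$ independent of $j$.

By \eqref{conf}, the coefficients of the geodesic vector fields $X_j$ converge in $L^2$ to those of $X$. Letting $t_j$ tend to $0$ fast enough, we obtain from \eqref{approx}
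$$\delta_j:=\norm{X_jf_j}_{L^2}\to 0.$$
Finally, given $0<\ep\leq 1$, we choose a smooth function on $M$ whose $L^2$ distance to $\ka$ is less than $\ep/2$. Using it as the second term of the splitting of $\ka_j$, we see that Assumption 3 holds for large $j$, with a constant $L=L(\ep)$ independent of $j$.

\subsection{End of the proof of Theorem \ref{th1}}

We apply Theorem \ref{th2} to $(g_j,f_j)$ and let $j\to\infty$. The function $F$ associated to $f$ by \eqref{lift} then satisfies
$$\int_{SM}\int_\mu^{2\mu}|\widehat F|^2d\eta\,dm\leq C\left(\frac{\ep}{\mu}+\frac{L(\ep)^2}{\mu^2}\right),$$
with $C$ independent of $\ep$. As $\ep$ is arbitrary, the left-hand side is $o(1/\mu)$ as $\mu\to\infty$. The same holds for negative frequencies, since $F$ is real. By Plancherel's theorem, as $h\to 0^+$,
$$\int_{SM}\int_\R|F(v,p+h)-F(v,p)|^2dp\,dm\lesssim h^2+\sum_{k\geq 0}\min(1,4^kh^2)\,o(2^{-k})=o(h).$$
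For $|p|<1/4$ and $h<1/4$, the difference $|F(v,p+h)-F(v,p)|$ is $0$ or $1$, and thus equals its square. The difference quotients of $F$ in $p$ therefore tend to $0$ in $L^1(SM\times(-1/4,1/4))$, and $\partial_pF=0$ on this set. It follows that $f$ is invariant under rotations, that is, $f$ is a function on $M$.

We now integrate by parts along the fibers in \eqref{weak}, using \eqref{conf} and $VH_0\phi=-X_0\phi$. This gives
$$\int_{SM}f\,X_0(e^\phi\zeta)\,dm_0=0$$
for all smooth $\zeta$, and by density for all $\zeta\in H^1(SM)$. Replacing $\zeta$ by $e^{-\phi}\zeta$, we get $X_0f=0$ in the sense of distributions. For a function on $M$, this means $df=0$. Since $M$ is connected, $f$ is constant. \QED

\section{Proof of Theorem \ref{th3}}\label{sec:th3}

Suppose that the statement fails for some $A$ and $\tau$, along a sequence $(M_j,g_j,\psi_j,T_j)$ with $T_j\to\infty$.

\vspace{0.2cm}

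\noindent{\bf Compactness of the metrics.} Since $\ka_j\geq 1$, the Gauss--Bonnet theorem gives $4\pi\leq 2\pi|\chi(M_j)|=\int_{M_j}\ka_j\leq A^2$, where $\chi(M_j)$ is the Euler characteristic. Hence the genus is bounded and, by the Cauchy--Schwarz inequality, the area is at least $16\pi^2/A^2$.

We write $g_j=e^{2\phi_j}g_{0,j}$ with $g_{0,j}$ hyperbolic, so that
$$\Delta_{0,j}\phi_j=\ka_je^{2\phi_j}-1.$$
The maximum principle gives $\phi_j\leq 0$. Thus $g_{0,j}$ has no closed geodesic shorter than $1/A$. By Mumford's theorem \cite{Mumford}, hyperbolic surfaces of a given genus with this property form a compact family up to diffeomorphisms. Passing to a subsequence, we may assume that $M_j=M$ and that $g_{0,j}\to g_0$ smoothly.

Since $\phi_j\leq 0$, the functions $\Delta_{0,j}\phi_j$ are bounded in $L^2$. So $\phi_j$ minus its average is bounded in $H^2$, and hence in $L^\infty$. The averages are bounded as well, by $\phi_j\leq 0$ and the lower bound on the area. Along a subsequence, $\phi_j\to\phi$ weakly in $H^2$, strongly in $H^1$ and uniformly. The inequality $\Delta_{0,j}\phi_j+1\geq e^{2\phi_j}$ passes to the limit. Thus $g=e^{2\phi}g_0$ satisfies the assumptions of Theorem \ref{th1}.

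We identify all unit tangent bundles by normalizing vectors. By \eqref{conf}, the coefficients of $X_j$ converge to those of $X$ in $L^2$, and the densities of the Liouville measures $m_j$ converge uniformly. By \eqref{conf} and the formula for $H_j=[V_j,X_j]$ which it implies, the functions $\psi_j$ are bounded in $H^1(SM)$. We may thus assume that they converge strongly in $L^2$.

\vspace{0.2cm}

\noindent{\bf End of the proof.} Let $\varphi^j_t$ be the geodesic flow of $g_j$, and set
$$f_j=\frac{1}{T_j^2}\int_0^{T_j}\int_0^{T_j}\psi_j\circ\varphi^j_{t-s}\,dt\,ds.$$
Then $|f_j|\leq 1$, $|X_jf_j|\leq 2/T_j$, and $f_j$ has mean zero for $m_j$. Any weak-$*$ limit $f$ of $f_j$ therefore satisfies \eqref{weak} and has mean zero. By Theorem \ref{th1}, $f=0$. Since $\psi_j$ converges strongly, we conclude that
$$\left\lVert\frac{1}{T_j}\int_0^{T_j}\psi_j\circ\varphi^j_t\,dt\right\rVert^2_{L^2(m_j)}=\int_{SM}f_j\,\overline{\psi_j}\,dm_j\longrightarrow 0.$$
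This contradicts the choice of the sequence. \QED

\end{document}
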